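\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{thm}[subsection]{Theorem}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{cor}[subsection]{Corollary}
\newtheorem{iprob}{Problem}
\renewcommand{\theiprob}{\Alph{iprob}}
\newtheorem{ithm}[iprob]{Theorem}
\theoremstyle{definition}
\newtheorem{remark}[subsection]{Remark}

\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\Fpbar}{\overline{\F}_p}
\newcommand{\Qpbar}{\overline{\Q}_p}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\rhobar}{\overline{\rho}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\diag}{diag}

\title{Crystalline lifts in singular weights}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

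\begin{abstract}
Bhatt, Gee and Kisin found a necessary condition for a semisimple
representation $G_{\Q_p}\to\GL_n(\Fpbar)$ to have a crystalline lift with
given Hodge--Tate weights, and conjectured that it is sufficient for
$p$-restricted weights. We prove sufficiency, in every dimension, for
distinct weights whose residues modulo~$p$ are pairwise either equal or far
apart. This includes the Steinberg weight for all $p>n$. We also show that
sufficiency fails for $p$-restricted weights with repetitions, for every
$n\ge5$ and $p\ge5$.
\end{abstract}

\maketitle

\section{Introduction}

When a crystalline representation of~$G_{\Q_p}$ has small Hodge--Tate
weights, Fontaine--Laffaille theory~\cite{FL} identifies them with the
$p$-adic digits of the tame inertial characters of its reduction.
For larger weights other digits appear, and one would like to know which.

Let $p$ be an odd prime, let $I\subset G_{\Q_p}$ be the inertia group, and let
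$\omega_r$ be a fundamental character of niveau~$r$. We give the cyclotomic
character Hodge--Tate weight~$-1$. For $\lambda\in\Z^n$ and $w\in S_n$, let
$\tau(\lambda,w)$ be the representation of~$I$ to which each cycle
$(i_1\,\dots\,i_r)$ of~$w$ contributes the $r$ Frobenius conjugates of
\[
 \omega_r^{-(p^{r-1}\lambda_{i_1}+p^{r-2}\lambda_{i_2}+\dots+\lambda_{i_r})}.
\]
For non-increasing $\lambda,\mu\in\Z^n$, write $\lambda\uparrow\mu$ if one can
pass from $\lambda$ to~$\mu$ by a sequence of reflections
\[
 (\nu_i,\nu_j)\longmapsto(\nu_j+kp,\ \nu_i-kp),\qquad
 i<j,\quad k\in\Z,\quad \nu_j+kp\ge\nu_i .
\]
Bhatt, Gee and Kisin~\cite[Thm.\ 1.2]{BGK} proved that if $\rho$ is
crystalline with Hodge--Tate weights~$\mu$, then
$\rhobar^{\mathrm{ss}}|_I\cong\tau(\lambda,w)$ for some $\lambda\uparrow\mu$
and some~$w$.

\begin{iprob}\label{converse}
Let $\rhobar:G_{\Q_p}\to\GL_n(\Fpbar)$ be semisimple, with
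$\rhobar|_I\cong\tau(\lambda,w)$ and $\lambda\uparrow\mu$. Does $\rhobar$ have
a crystalline lift with Hodge--Tate weights~$\mu$?
\end{iprob}

It is explained in~\cite[\S1]{BGK} that the answer is yes for $n=2$ but no in
general, and it is conjectured there that the answer is yes when $\mu$ is
\emph{$p$-restricted}, meaning that $\mu_i-\mu_{i+1}\le p$ for all~$i$. When
$\mu$ is also \emph{regular} (the $\mu_i$ are distinct), this is the equality
$W^{\mathrm{cris}}(\rhobar)=W^{\mathrm{explicit}}(\rhobar)$
of~\cite[Conj.\ 1.6]{BGK}. That equality would turn the weight part of
Serre's conjecture, as formulated by Gee--Herzig--Savitt
\cite[Conj.\ 5.1.7]{GHS}, into a combinatorial recipe.

If $\lambda=\mu$, one can lift by sums of inductions of crystalline
characters. This is the only case that arises when $\mu_1-\mu_n\le p$, the
range studied by Bartlett~\cite{Bar1}, in which Pham--Yin~\cite{PY} have
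recently studied the deformation rings. For restricted regular~$\mu$ and
sufficiently generic~$\rhobar$, lifts are supplied by the work of
Le--Le~Hung--Levin--Morra~\cite{LLLM} on Herzig's conjecture, and there has
been further progress for $n=3$ in~\cite{BLL}. Genericity excludes every
\emph{singular} weight, that is, every~$\mu$ with two entries congruent
modulo~$p$. We know of no earlier answer to Problem~\ref{converse} in
arbitrary dimension for singular weights beyond the range $\mu_1-\mu_n\le p$.

Call $\mu$ \emph{non-resonant} if
\[
 \mu_i-\mu_j\not\equiv s\pmod p\qquad
 \text{for all $i,j$ and all integers }1\le s\le\frac{\mu_1-\mu_n}{p-1}.
\]
Any number of the $\mu_i$ may be congruent to one another. The case $i=j$
says that $\mu_1-\mu_n<p(p-1)$. If $p>n$, a $p$-restricted weight is
non-resonant as soon as no $\mu_i-\mu_j$ is congruent to one of
$1,\dots,n-1$.

\begin{ithm}[Theorem~\ref{thm:lifts}, Corollary~\ref{cor:steinberg}]\label{main}
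Problem~\ref{converse} has a positive answer for every regular
non-resonant~$\mu$, whether or not it is $p$-restricted. In particular, it has
a positive answer for the Steinberg weight $\mu=((n-1)p,\dots,p,0)$ whenever
$p>n$.
\end{ithm}

Regularity cannot be dropped, even for restricted weights.

\begin{ithm}[Theorem~\ref{thm:counter}]\label{counter}
Let $p\ge5$ and $n\ge5$. Problem~\ref{converse} has a negative answer for the
$p$-restricted weight $\mu=(p+2,2,0,\dots,0)$, with
$\lambda=(p,2,2,0,\dots,0)$ and a suitable irreducible~$\rhobar$.
\end{ithm}

Thus the conjecture is false in the generality in which it is phrased
after~\cite[Thm.\ 1.2]{BGK}. Serre weights correspond to regular~$\mu$, so
Theorem~\ref{counter} does not contradict~\cite[Conj.\ 1.6]{BGK}. We prove
nothing about the automorphic part of that conjecture, and the following case
of its local part is also beyond our methods.

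\begin{iprob}
Does Problem~\ref{converse} have a positive answer for the regular
$p$-restricted weights which are resonant?
\end{iprob}

\medskip

To prove Theorem~\ref{main} we construct Wach modules. A Wach module is given
by two matrices of power series, $P$ for Frobenius and $G$ for a
generator~$\gamma$ of the cyclotomic Galois group, subject to
$G=P\varphi(G)\gamma(P)^{-1}$. We first ask only that the right-hand side be
integral. In characteristic zero the solutions of this weaker problem are
parametrized by flags, so we know the dimension of their closure~$\cY$. We
then impose the equation itself. Counting equations bounds the dimension of
the solution space from below, while the dimension of the Emerton--Gee
stack~\cite{EG} bounds that of its special fibre from above. For regular~$\mu$
the two bounds force every solution modulo~$p$ which lies in~$\cY$ to lift.
Non-resonance is what lets us compare Wach modules with Galois
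representations modulo~$p$.

What remains is to find the Wach module of~$\rhobar$ inside~$\cY$. After
rescaling the variable by~$p^{1/p}$, this becomes a Hermite--Pad\'e
approximation problem for the series $(1+x^p)^{a_i}$. It splits into $p$
pieces according to the exponent of~$x$ modulo~$p$, and the relation
$\lambda\uparrow\mu$ makes each piece solvable for generic~$a_i$. In a singular
weight the relevant $a_i$ are far from generic: for the Steinberg weight they
are all zero. This does no harm, because $\cY$ is closed.

\begin{remark}
Several of these steps have precedents. Producing a lift by comparing a
count of equations with a bound on the special fibre is the method of
Khare--Wintenberger~\cite{KW}, and Emerton and Gee used dimension bounds on
their stack to construct crystalline lifts in~\cite{EG}. Letting the
parameter~$a$ in a monodromy condition vary freely is the idea behind the
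universal local models of~\cite{LLLM}. Lemma~\ref{lem:point} is a relative of
Boixeda Alvarez's theorem~\cite{BA} on the torus fixed points of components
of an affine Springer fibre, which also rests on the non-vanishing of
determinants. The passage from an approximate Wach module to an exact one
follows Berger--Li--Zhu~\cite{BLZ}.
\end{remark}

\section{The regular case}\label{sec:regular}

Let $E/\Q_p$ be a finite extension, which we enlarge as needed, with ring of
integers~$\cO$, uniformizer~$\varpi$ and residue field~$\F$. Let $\varphi$ and
$\Gamma=\Z_p^\times$ act on $\Z_p[[\pi]]$ by $\varphi(1+\pi)=(1+\pi)^p$ and
$a(1+\pi)=(1+\pi)^a$. Let $\Delta\subset\Gamma$ be the torsion subgroup and
put $\gamma=1+p\in\Gamma$. Following Wach~\cite{Wach}, we use
\[
 u=-p+\sum_{a\in\F_p}(1+\pi)^{[a]},\qquad q=u+p .
\]
Then $\Z_p[[\pi]]^\Delta=\Z_p[[u]]=\Z_p[[q]]$, and $u$ and~$q$ are unit
multiples of $\pi^{p-1}$ and $\varphi(\pi)/\pi$ respectively. We have
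\begin{equation}\label{eq:action}
\begin{gathered}
 \varphi(u)\in uq^{p-1}\Z_p[[u]]^\times,\qquad
 \varphi(u)\equiv u^p \pmod{pu},\\
 \gamma(u)=u(1+qv),\qquad v=v(u)\in-1+q\Z_p[[u]].
\end{gathered}
\end{equation}
The second line holds because $\gamma$ fixes the points $u=0$ and $q=0$, and
acts on the cotangent space at $q=0$ by $1+p$. We write $A(0)$ and $A(-p)$ for
the values of a series~$A$ at these two points.

Let $R$ be $\cO$ or an $\F$-algebra. A \emph{Wach pair of height~$h$} over~$R$
consists of matrices $P\in M_n(R[[u]])$ and $G\in1+uM_n(R[[u]])$ such that
\[
 q^hP^{-1}\in M_n(R[[u]]),\qquad P\varphi(G)=G\gamma(P).
\]
It defines an \'etale $(\varphi,\Gamma)$-module with a $\Delta$-invariant
basis~$e$, on which $\varphi(e)=eP$ and $\gamma(e)=eG$. In the basis $eB$ the
matrices are $B^{-1}P\varphi(B)$ and $B^{-1}G\gamma(B)$. We use the following
two results.
\begin{itemize}
\item[(W)] The Galois representations defined by Wach pairs of height~$h$
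over~$\cO$ are exactly the lattices in crystalline representations with
Hodge--Tate weights in $[0,h]$. The weights are $\mu$ if and only if $P$ has
\emph{type~$\mu$}, by which we mean that its elementary divisors over $E[[q]]$
are the~$q^{\mu_i}$. See \cite[Prop.\ III.4.2, Thm.\ III.4.4]{Berger}, and
also~\cite{KR}. (A Wach module has a $\Delta$-invariant basis, by averaging.)
\item[(EG)] The reduced moduli stack $\cX_{n,\mathrm{red}}$ of rank~$n$ \'etale
$(\varphi,\Gamma)$-modules for~$\Q_p$ is an algebraic stack of finite
presentation over~$\F_p$, of dimension $n(n-1)/2$. See
\cite[Thm.\ 6.5.1]{EG}.
\end{itemize}

Given $\lambda\in\Z^n$, $w\in S_n$ and $t\in(\F^\times)^n$, let $P_0$ be the
matrix defined by $\varphi(e_i)=t_iu^{\lambda_i}e_{w(i)}$. Let
$G_0=\diag(g_i)$, where the $g_i\in1+u\F[[u]]$ are the unique solution of
$g_{w(i)}=(u/\gamma(u))^{\lambda_i}\varphi(g_i)$. In particular
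\begin{equation}\label{eq:G0}
 g_{w(i)}\equiv1+\lambda_iu\pmod{u^2}.
\end{equation}
If all the $\lambda_i$ lie in $[0,h]$, then $(P_0,G_0)$ is a Wach pair of
height~$h$. The associated Galois representation $\rhobar(\lambda,w,t)$
restricts to $\tau(\lambda,w)$ on~$I$. It has one summand for each cycle
of~$w$, and varying~$t$ gives all unramified twists of these summands.

For $0\le r<p$ put
$\lambda^{(r)}=(\lceil(\lambda_i-r)/p\rceil)_i$, so that
$\lambda=\sum_r\lambda^{(r)}$. If $\lambda_i\ge0$, then $\lambda_i^{(r)}$
counts the integers in $[0,\lambda_i)$ which are congruent to~$r$ modulo~$p$.
We write $\lambda\preceq\mu$ if, for each~$r$, the vector $\lambda^{(r)}$ is
majorized by~$\mu^{(r)}$, that is, dominated by it after both are sorted.

\begin{thm}\label{thm:lifts}
Let $\mu$ be regular and non-resonant, and let
$\rhobar:G_{\Q_p}\to\GL_n(\Fpbar)$ be semisimple. Then $\rhobar$ has a
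crystalline lift with Hodge--Tate weights~$\mu$ if and only if
$\rhobar|_I\cong\tau(\lambda,w)$ for some $\lambda\uparrow\mu$ and $w\in S_n$.
\end{thm}

\begin{proof}
Necessity is \cite[Thm.\ 1.2]{BGK}. For sufficiency we may suppose that
$n\ge2$ and, after twisting, that $\mu_n=0$. Put
\[
 h=\mu_1,\qquad d=\sum_i\mu_i,\qquad m=2h .
\]
By Lemma~\ref{lem:cycles} we may write $\rhobar=\rhobar(\lambda,w,t)$ with
$\lambda\preceq\mu$, where $\lambda$ need no longer be non-increasing. The
$\lambda_i$ then lie in $[0,h]$ and have sum~$d$.

\smallskip\noindent\emph{The scheme~$\cY$.}
Let $\cV$ be the affine $\cO$-scheme of finite type whose $R$-points are the
pairs $(P,G)$ of matrices over $R[u]$, with entries of degree less than~$m$,
such that:
\begin{itemize}
\item $G\equiv1\pmod u$;
\item $\det P=q^d\delta$, with $\delta\in R[u]$ and
$\delta(0)\delta(-p)\in R^\times$;
\item $P\varphi(G)\operatorname{adj}(\gamma(P))\equiv0\pmod{q^d}$.
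\end{itemize}
Computing in $R[u]/(u^mq^{d+1})$, we see that
\[
 G^+:=P\varphi(G)\gamma(P)^{-1}
\]
is well defined modulo $u^mq$, with coefficients that are regular functions
on~$\cV$.

By Lemma~\ref{lem:flags}, the type of~$P$ at a $\Qpbar$-point of~$\cV$ is
determined by the characteristic polynomial of $G^+(-p)$. So the points of
type~$\mu$ form a closed subset of the generic fibre. Let $\cY\subset\cV$ be
its reduced closure, which is flat over~$\cO$. By the same lemma, these points
are obtained by choosing~$G$, then a full flag (as $\mu$ is regular), and then
a basis modulo~$q^m$ of the lattice determined by the flag, to serve as the
rows of~$P$. That lattice has colength~$d$ in $\Qpbar[[q]]^n$. The only other
condition is the open one $\delta(0)\ne0$. Hence the generic fibre of~$\cY$,
which is nonempty by Lemma~\ref{lem:point}, is irreducible of dimension $D+N$,
where
\[
 D=\frac{n(n-1)}2+n(nm-d),\qquad N=n^2(m-1).
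\]

We have $G^+\equiv1\pmod u$ on~$\cY$, because $P(0)$ is invertible in
characteristic zero. At an $\cO$-point of~$\cY$, the matrices $q^hP^{-1}$
and~$G^+$ lie in $M_n(\cO[[u]])$. If we write $G^+=1+uA$, then
Lemma~\ref{lem:flags} shows that
\begin{equation}\label{eq:sen}
 A(-p)\ \text{is semisimple, with eigenvalues}\
 \frac{1-(1+p)^{-\mu_i}}p\equiv\mu_i\pmod p .
\end{equation}
By flatness, every $\Fpbar$-point of~$\cY$ lifts to an $\cO$-point after
enlarging~$\cO$. At such a point, therefore, $u^hP^{-1}$ is integral, and the
coefficient of~$u$ in~$G^+$ has eigenvalues $\mu_i\bmod p$.

\smallskip\noindent\emph{The scheme~$\cW$.}
Let $\cW\subset\cY$ be cut out by the $N$ equations
$G^+\equiv G\pmod{u^m}$. Suppose that $(P,G)\in\cW(R)$, where $R$ is $\cO$ or
a reduced $\Fpbar$-algebra of finite type. Then $q^hP^{-1}$ is integral; in
the second case this can be checked at closed points. Since $(p-1)m>h$,
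it follows from~\eqref{eq:action} that the operator
$Z\mapsto P\varphi(Z)\gamma(P)^{-1}$ carries $u^m(p,u)^kM_n(R[[u]])$ into
$u^m(p,u)^{k+1}M_n(R[[u]])$ for every $k\ge0$. It therefore has a unique fixed
point $G^\infty\equiv G\pmod{u^m}$, and $(P,G^\infty)$ is a Wach pair of
height~$h$.

We claim that
\begin{equation}\label{eq:dim}
 \dim\cW_{\F}\le D .
\end{equation}
The pairs $(P,G^\infty)$ define a morphism
$(\cW_{\Fpbar})_{\mathrm{red}}\to\cX_{n,\mathrm{red}}$. By~(EG), it is enough
to show that its fibre over the image of a point $(P,G)\in\cW(\Fpbar)$ has
dimension at most $n(nm-d)$. A point of this fibre is a point
$(P',G')\in\cW(\Fpbar)$ together with a matrix $B\in\GL_n(\Fpbar((u)))$ which
transforms $(P,G^\infty)$ into $(P',G'^\infty)$. It is determined by~$B$. As
$\mu$ is non-resonant, Lemma~\ref{lem:rigid} gives
$B\in\GL_n(\Fpbar[[u]])$. So $B\mapsto B^{-1}P\bmod u^m$ is a morphism from
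the reduced fibre to the vector space
\[
 M_n(\Fpbar[[u]])\,P\,/\,u^mM_n(\Fpbar[[u]]),
\]
which has dimension $n(nm-d)$.

We check that this morphism is injective on points. Suppose that $B_1$
and~$B_2$ have the same image, and put $P_i=B_i^{-1}P\varphi(B_i)$ and
$C=B_2^{-1}B_1$. Then $CP_1\equiv P_1\pmod{u^m}$. Hence
$C\equiv1\pmod{u^h}$, and $\varphi(C)\equiv1\pmod{u^m}$. It follows that
$P_2=CP_1\varphi(C)^{-1}$ is congruent to~$P_1$ modulo~$u^m$. Both have degree
less than~$m$, so they are equal, and
$C-1=P_1\varphi(C-1)P_1^{-1}$. If $C-1$ had finite valuation $s\ge h$, this
would give $s\ge ps-h$, which is impossible. Thus $B_1=B_2$, and
\eqref{eq:dim} follows.

\smallskip\noindent\emph{The lift.}
By Lemma~\ref{lem:point}, the point $z=(P_0,G_0\bmod u^m)$ lies in~$\cY$, and
hence in~$\cW$. The local ring of~$\cY$ at~$z$ has dimension $D+N+1$, so that
of~$\cW$ has dimension at least $D+1$. In view of~\eqref{eq:dim}, the element
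$\varpi$ is not nilpotent in the latter ring. After enlarging~$\cO$ we can
therefore lift $z$ to a point $(P,G)\in\cW(\cO)$. The Wach pair $(P,G^\infty)$
reduces to $(P_0,G_0)$, by the uniqueness of the fixed point, and $P$ has
type~$\mu$. By~(W), it defines the required lift.
\end{proof}

\begin{lem}\label{lem:flags}
Let $K$ be an algebraic extension of~$\Q_p$, and let $H\in1+qM_n(K[[q]])$.
There is a unique $Y\in1+qM_n(K[[q]])$ with $H\gamma(Y)=Y$. If $P$ has
type~$\mu$, not necessarily regular, then $PH\gamma(P)^{-1}$ lies in
$M_n(K[[q]])$ if and only if
\[
 P\in\GL_n(K[[q]])\,q^\mu g\,Y^{-1}\qquad\text{for some }g\in\GL_n(K).
\]
In that case $PH\gamma(P)^{-1}\bmod q$ is conjugate to
$\diag((1+p)^{-\mu_i})$.
\end{lem}

\begin{proof}
Since $1+p$ is not a root of unity, we can solve for~$Y$ one coefficient at a
time, and likewise find a uniformizer~$\ell$ of $K[[q]]$ with
$\gamma(\ell)=(1+p)\ell$. The matrix $PH\gamma(P)^{-1}=(PY)\gamma(PY)^{-1}$ has
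unit determinant. It is therefore integral if and only if the lattice spanned
by the rows of~$PY$ is stable under~$\gamma$. The eigenvalues of~$\gamma$ on
the powers of~$\ell$ are distinct, so the stable lattices are those of the
form $\prod_k\ell^kV_k$ for an increasing filtration $(V_k)$ of~$K^n$. Those
of type~$\mu$ are the row spans of the matrices $q^\mu g$. Finally, if
$PY=Uq^\mu g$, then $PH\gamma(P)^{-1}=U(q/\gamma(q))^\mu\gamma(U)^{-1}$.
\end{proof}

\begin{lem}\label{lem:rigid}
Let $(P,G)$ and $(P',G')$ be Wach pairs of height~$h$ over~$\Fpbar$, and let
$\Theta$ and $\Theta'$ be the coefficients of~$u$ in $G$ and~$G'$. Suppose that
no eigenvalue of~$\Theta$ differs from an eigenvalue of~$\Theta'$ by $\pm s$,
for an integer $1\le s\le h/(p-1)$. Then any $B\in\GL_n(\Fpbar((u)))$ which
transforms one pair into the other lies in $\GL_n(\Fpbar[[u]])$.
\end{lem}

\begin{proof}
By symmetry it is enough to show that $B$ is integral. Suppose instead that
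$B=u^{-s}B_0+\cdots$, with $B_0\ne0$ and $s\ge1$. From
$\varphi(B)=P^{-1}BP'$ we obtain $ps\le h+s$. By~\eqref{eq:action} we have
$\gamma(u)\equiv u-u^2\pmod{(p,u^3)}$. Comparing the coefficients of $u^{1-s}$
in $G\gamma(B)=BG'$ now gives $(\Theta+s)B_0=B_0\Theta'$. So $\Theta+s$
and~$\Theta'$ have a common eigenvalue, contrary to hypothesis.
\end{proof}

\begin{lem}\label{lem:point}
In the notation of the proof of Theorem~\ref{thm:lifts}, we have
$(P_0,\overline G)\in\cY(\Fpbar)$ for every diagonal matrix
$\overline G\equiv1\pmod u$ over $\Fpbar[u]$ of degree less than~$m$.
\end{lem}

\begin{proof}
These pairs form an affine space inside~$\cV$, and $\cY$ is closed in~$\cV$.
We may therefore assume that the vector of linear coefficients
of~$\overline G$ lies in a nonempty Zariski open subset of~$\Fpbar^n$, to be
specified below. Lift $\overline G$ to a diagonal matrix~$G$ over $\cO[u]$ of
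degree less than~$m$, with entries $g_i=1+a_iu+\cdots$. Since $\cY$ is stable
under left multiplication of~$P$ by $\GL_n(\cO)$, it suffices to find a point
$(P,G)\in\cY(\cO)$ with $P\equiv u^\lambda\pmod\varpi$.

We first compute the matrix $Y=\diag(Y_i)$ which Lemma~\ref{lem:flags}
attaches to $H=\varphi(G)$. Put $y=\varphi(u)/p$. By~\eqref{eq:action},
\[
 \gamma(y)=y\bigl(1+p(1+y)v(py)\bigr).
\]
So $Y_i=\sum_kf_{ik}y^k$ is the unique series in $1+yE[[y]]$ killed by the
operator
\[
 F\longmapsto p^{-1}\bigl(g_i(py)F(\gamma(y))-F(y)\bigr).
\]
This operator preserves each of the modules $y^k\cO[[y]]$, and modulo~$p$ it
is $F\mapsto a_iyF-y(1+y)F'$. In particular it acts by a unit on
$y^k\cO[[y]]/y^{k+1}\cO[[y]]$ for $0<k<p$. Solving recursively, we find that
\[
 f_{ik}\in\cO,\qquad f_{ik}\equiv\binom{a_i}k\pmod\varpi\qquad(0\le k<p).
\]
Let $\widetilde Y_i=\sum_{k<p}f_{ik}y^k$. As $q^{p-1}$ divides~$y$ in $E[[q]]$
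and $h<p(p-1)$, we have $\widetilde Y\equiv Y\pmod{q^{h+1}}$.

Now choose $c\in\cO$ with $c^p=p$, and put $q=cx$. Then
$\cO[[u]]\subset\cO[[x]]$ and $u=c(x-c^{p-1})$. Since
$y\in u^p/p+u\Z_p[[u]]$, we have $y\equiv x^p\pmod{\varpi\cO[[x]]}$, and so
\begin{equation}\label{eq:Ymodp}
 \widetilde Y_i\equiv\sum_{k<p}\binom{a_i}kx^{pk}\pmod{\varpi\cO[[x]]}.
\end{equation}
For $b=(b_{ij})\in\GL_n(\cO)$, consider the map on row vectors
\[
 \Psi:\cO[[x]]^n\longrightarrow\bigoplus_j\cO[x]/(x^{\mu_j}),\qquad
 f\longmapsto f\widetilde Yb .
\]
Its kernel~$L$ is spanned by the rows of $x^\mu b^{-1}\widetilde Y^{-1}$. Let
$M$ be the module of polynomial vectors~$f$ with $\deg f_i<\lambda_i$ for
all~$i$. Both $M$ and the target of~$\Psi$ are free of rank~$d$ over~$\cO$.

By~\eqref{eq:Ymodp}, the reduction of $\Psi|_M$ preserves exponents of~$x$
modulo~$p$. Its block for the residue~$r$ has entries
\[
 b_{ij}\binom{a_i}{s-k},\qquad 0\le k<\lambda^{(r)}_i,\quad
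 0\le s<\mu^{(r)}_j .
\]
Since $\lambda\preceq\mu$ and $\mu_1^{(r)}<p$, Lemma~\ref{lem:det} shows that
the determinant of each block is a nonzero polynomial in $a$ and~$b$
over~$\F_p$. Thus, for $a\bmod\varpi$ in a nonempty open set, we can choose
$b\in\GL_n(\cO)$ so that $\Psi|_M$ is an isomorphism.

It follows that for each~$i$ there is an element of~$L$ in
$x^{\lambda_i}e_i+M$, where the $e_i$ are now the standard row vectors. Let
$Q(x)$ be the matrix with these rows. Its determinant is monic of degree~$d$,
and is divisible by~$x^d$ because the rows lie in~$L$. So $\det Q=x^d$, and
the rows of~$Q$ span~$L$. Set
\[
 P=Q(q/c)\,c^\lambda .
\]
The $(i,j)$ entry of $P-q^\lambda$ is an $\cO$-linear combination of the
monomials $c^{\lambda_j-k}q^k$ with $k<\lambda_j$. Hence $P$ is a matrix over
$\cO[u]$ of degree at most~$h$, with $P\equiv u^\lambda\pmod\varpi$ and
$\det P=q^d$. Because $c^\lambda$ commutes with~$\widetilde Y$, and
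$\widetilde Y\equiv Y\pmod{q^{h+1}}$, we have
\[
 P\in\GL_n(E[[q]])\,q^\mu\,(b^{-1}c^\lambda)\,Y^{-1}.
\]
By Lemma~\ref{lem:flags}, $(P,G)$ is an $\cO$-point of~$\cY$.
\end{proof}

\begin{lem}\label{lem:det}
Let $p\ge\kappa_1\ge\dots\ge\kappa_n\ge0$ be integers, and let $\nu\in\Z^n$ be
majorized by~$\kappa$. Consider the square matrix with rows $(j,s)$ for
$0\le s<\kappa_j$, columns $(i,k)$ for $0\le k<\nu_i$, and entries
$b_{ij}\binom{a_i}{s-k}$, taken to be zero if $s<k$. Its determinant is a
nonzero element of $\F_p[a_i,b_{ij}]$.
\end{lem}

\begin{proof}
Take the homogeneous part of the highest possible degree in~$a$, specialize
$b_{ij}$ to~$\beta_i^j$, and scale the rows and columns by the units $s!$
and~$1/k!$. This reduces us to the matrix with entries
\[
 \beta_i^j\binom sk a_i^{s-k}.
\]
Its rows are the pairs $(j,s)$ with $0\le s<p$ and $1\le j\le n_s$, where
$n_s=\#\{j:\kappa_j>s\}$. By the Gale--Ryser theorem~\cite{Ryser}, our
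hypothesis says that there is a matrix of zeros and ones with row sums~$\nu_i$
and column sums~$n_s$. We prove non-vanishing for arbitrary sequences
$(\nu_1,\dots,\nu_l)$ and $(n_0,\dots,n_{p-1})$ admitting such a matrix, by
induction on~$l$. The case $l=0$ is trivial.

Take the Laplace expansion along the columns $(l,k)$. A set of $\nu_l$ rows
has vanishing minor if two of its rows have the same~$s$. Otherwise, by
Vandermonde's formula, the minor is a nonzero constant multiple of
\[
 \beta_l^{\sum j}\,a_l^{\sum s-\binom{\nu_l}2}.
\]
The complementary minor involves neither $a_l$ nor~$\beta_l$. Among these sets
of rows, first maximize $\sum j$, and then $\sum s$. There is a unique
maximizer, namely $\{(n_s,s):s\in\Sigma\}$, where $\Sigma$ consists of the
$\nu_l$ indices~$s$ with the largest~$n_s$, ties being broken in favour of
larger~$s$. It therefore suffices to show that its complementary minor is
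nonzero. This minor is the determinant attached to
$(\nu_1,\dots,\nu_{l-1})$ and $(n_s-1_\Sigma(s))_s$.

To apply the inductive hypothesis, we need a matrix of zeros and ones, with
the original row and column sums, whose last row is~$1_\Sigma$. This comes
from Ryser's interchanges. Suppose that the last row has a~$1$ in a column
$s\notin\Sigma$ and a~$0$ in a column $s'\in\Sigma$. As $n_{s'}\ge n_s$, some
other row has a~$0$ in column~$s$ and a~$1$ in column~$s'$. Switching these
four entries preserves all the sums, and brings the last row closer
to~$1_\Sigma$.
\end{proof}

\begin{lem}\label{lem:cycles}
Suppose that $\rhobar$ is semisimple, that $\rhobar|_I\cong\tau(\lambda,w)$,
and that $\lambda\uparrow\mu$. Then $\rhobar\cong\rhobar(\lambda',w',t)$ for
some $\lambda'\preceq\mu$ and some $w'$ and~$t$.
\end{lem}

\begin{proof}
A reflection $(\nu_i,\nu_j)\mapsto(\nu_j+kp,\nu_i-kp)$ preserves
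$\nu_i^{(r)}+\nu_j^{(r)}$. So each step in the definition of~$\uparrow$ adds to
$\nu^{(r)}$ a non-negative multiple of a positive root. Since $\lambda^{(r)}$
and $\mu^{(r)}$ are non-increasing, we get $\lambda\preceq\mu$.

Define $\xi\in\Z_{(p)}^n$ by $\lambda_i=p\xi_i-\xi_{w(i)}$. The exponent
attached to a cycle $(i_1\,\dots\,i_r)$ is $-(p^r-1)\xi_{i_1}$, so
$\tau(\lambda,w)$ depends only on the $\xi_i$ modulo~$\Z$. If these classes are
distinct along every cycle, then all the summands of $\rhobar(\lambda,w,t)$ are
irreducible. In that case we are done, since a semisimple representation is
determined by its restriction to~$I$ up to unramified twists of its
irreducible summands.

Otherwise there are a cycle, of length~$r$ say, and an integer $0<f<r$, such
that $k_i=\xi_i-\xi_{w^f(i)}$ is an integer for every~$i$ in the cycle. The
$k_i$ sum to zero, so we may choose~$i$ with $k_ik_{w(i)}\le0$. Put
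$j=w^f(i)$ and $w'=w\circ(i\,j)$, and define
$\lambda'_l=p\xi_l-\xi_{w'(l)}$ for all~$l$. Then $\lambda'$ differs
from~$\lambda$ only in the coordinates
$(\lambda'_i,\lambda'_j)=(\lambda_j+pk_i,\lambda_i-pk_i)$, and
\[
 |\lambda'_i-\lambda'_j|=|pk_i+k_{w(i)}|\le|pk_i-k_{w(i)}|
 =|\lambda_i-\lambda_j| .
\]
Thus $\lambda_i'$ and $\lambda_j'$ lie between $\lambda_i$ and~$\lambda_j$, and
the first sentence of the proof gives $\lambda'\preceq\lambda$. We also have
$\tau(\lambda',w')\cong\tau(\lambda,w)$, and $w'$ has one more cycle than~$w$.
After finitely many such steps we reach the previous case.
\end{proof}

\subsection{The Steinberg weight}
When all the Hodge--Tate weights are divisible by~$p$, the relation~$\uparrow$
reduces to the dominance order.

\begin{cor}\label{cor:steinberg}
Let $p>n$. A semisimple representation $\rhobar:G_{\Q_p}\to\GL_n(\Fpbar)$ has
a crystalline lift with Hodge--Tate weights $0,p,\dots,(n-1)p$ if and only if
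$\rhobar|_I\cong\tau(\nu,w)$ for some $w\in S_n$ and some $\nu$ majorized by
$\eta=(n-1,\dots,1,0)$.
\end{cor}

\begin{proof}
The weight $p\eta$ is non-resonant, because $(n-1)p<p(p-1)$. The reflections
defining~$\uparrow$ preserve $p\Z^n$, and on this set they realize the
addition of $p$ times any positive root. So $\lambda\uparrow p\eta$ if and only
if $\lambda=p\nu$ with $\nu$ dominated by~$\eta$. Since
$\tau(p\nu,w)\cong\tau(\nu,w)$, the result follows from
Theorem~\ref{thm:lifts}.
\end{proof}

For instance, let $n=5$ and $p\ge7$. An irreducible representation whose
digits are $3,2,2,2,1$, in any order, has a crystalline lift with weights
$0,p,2p,3p,4p$. No such lift is induced from a crystalline character of the
unramified quintic extension, since the reduction would then have digits
$0,1,2,3,4$.

\section{The irregular case}\label{sec:irregular}

We now prove Theorem~\ref{counter}. A Hodge--Tate weight of high multiplicity
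provides many vectors which are fixed by~$\gamma$ to high order, and these
restrict the way in which the cokernel of Frobenius can degenerate modulo~$p$.
That repeated weights can make large weights behave like small ones was
observed, in a different setting, by Bartlett~\cite{Bar2}.

\begin{thm}\label{thm:counter}
Let $p\ge5$ and $n\ge5$, and put
\[
 \mu=(p+2,2,0,\dots,0),\qquad \lambda=(p,2,0,2,0,\dots,0),\qquad
 w=(1\,2\,\dots\,n).
\]
There is no crystalline representation~$\rho$ of $G_{\Q_p}$ with Hodge--Tate
weights~$\mu$ and $\rhobar^{\mathrm{ss}}|_I\cong\tau(\lambda,w)$.
\end{thm}

This implies Theorem~\ref{counter}. Indeed, after relabelling the indices,
$\lambda$ becomes $(p,2,2,0,\dots,0)$, and the reflection
$(p,2)\mapsto(p+2,0)$ in the first and third coordinates takes this to~$\mu$.

\begin{proof}
Suppose that $\rho$ exists. Up to sign, the exponent defining
$\tau(\lambda,w)$ is congruent to $1+2p^{n-4}+2p^{n-2}$ modulo $p^n-1$. Exactly
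one of its digits equals~$1$, so the $n$ conjugate characters are distinct.
Hence $\rhobar$ is irreducible, and isomorphic to $\rhobar(\lambda,w,t)$ for
some~$t$.

By~(W), a lattice in~$\rho$ comes from a Wach pair $(P,G)$ over~$\cO$ of height
$h=p+2$, with $P$ of type~$\mu$. Write $G=1+uA$. As in~\eqref{eq:sen},
Lemma~\ref{lem:flags} shows that $A(-p)$ has rank~$2$, and that its eigenvalues
reduce to $0$ and~$2$. By~\eqref{eq:G0}, the coefficient of~$u$ in~$G_0$ is
\[
 \Theta_0=\diag(0,0,2,0,2,0,\dots,0).
\]
Since $h/(p-1)<2$ and $2\not\equiv\pm1\pmod p$, Lemma~\ref{lem:rigid} applies.
After a change of basis, we may thus assume that $(P,G)$ reduces to
$(P_0,G_0)$.

Let $C$ be the quotient of the module of row vectors $\cO[[u]]^n$ by the span
of the rows of~$P$. It is finite free over~$\cO$, because $\det P_0\ne0$. The
positive entries of~$\lambda$ are in positions $1$, $2$ and~$4$, so the
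standard row vectors $e_1,e_2,e_4$ give a basis of $C/(\varpi,u)C$.

The left kernel of $A(-p)$ is a direct summand of~$\cO^n$ of rank $n-2$. Its
reduction lies in the left kernel of~$\Theta_0$, and so equals it. For
$i\in\{1,2,4\}$ we can therefore choose $\ell_i\in\cO^n$ lifting~$e_i$, with
$\ell_iA(-p)=0$. Then $\ell_iA(0)\in p\cO^n$, and we may define
\[
 z_i=\ell_i+u\,\frac{\ell_iA(0)}{p\,v(0)}\in\cO[u]^n,\qquad f_i=\varphi(z_i).
\]
By~\eqref{eq:action} we have $\gamma(z_i)\equiv z_iG\pmod{u^2}$. Applying
$\varphi$, and using $2(p-1)\ge h$, we obtain
\[
 \gamma(f_i)\equiv f_i\,\varphi(G)\pmod{q^h}.
\]

Let $Y$ and~$g$ be as in Lemma~\ref{lem:flags}, for $H=\varphi(G)$. The last
congruence says that $f_iY$ is fixed by~$\gamma$ modulo~$q^h$, and so it is
congruent to a constant vector. On the other hand, $f\mapsto fYg^{-1}$ induces
an isomorphism
\[
 C[1/p]\cong E[q]/(q^{p+2})\oplus E[q]/(q^2),
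\]
and the constants on the right form a space of dimension~$2$. So the images of
$f_1,f_2,f_4$ in~$C$ span a free $\cO$-module of rank at most~$2$. But
$f_i\equiv e_i\pmod{(\varpi,u)}$, so this module surjects onto the
three-dimensional space $C/(\varpi,u)C$. This is a contradiction.
\end{proof}

\begin{remark}
The weight in Theorem~\ref{thm:counter} is non-resonant, and the proof of
Lemma~\ref{lem:point} does not use regularity. The step of
Section~\ref{sec:regular} which fails here is the dimension count. The flag
variety attached to~$\mu$ has dimension $2n-3$, which is less than the
dimension $n(n-1)/2$ of the Emerton--Gee stack, so the two bounds no longer
force a lift.
\end{remark}

\end{document}
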